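\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\bb}{\mathbf b}
\newcommand{\MM}{\mathsf M}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Exponential spacetime bounds for the defocusing energy-critical nonlinear Schr\"odinger equations of second and fourth order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the defocusing energy-critical equations $iu_t+(-\Delta)^mu=-|u|^{\frac{4m}{d-2m}}u$ with $m=1,2$. In every dimension $d>2m$, and with no symmetry assumption, we show that the scattering norm of a solution of energy $E$ is at most $\exp(C(1+E)^C)$. Global regularity for some slightly supercritical equations with non-radial data follows.
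\end{abstract}

\section{Introduction}
This paper is concerned with the size of solutions to
\begin{equation}\label{nls}
\left\{\aligned iu_t+(-\Delta)^mu&=-|u|^{p-1}u\quad\text{in }\R\times\R^d,\\ u(0)&=u_0\in\dot H^m(\R^d),\endaligned\right.
\end{equation}
where $m\in\{1,2\}$, $d>2m$ and $p=\frac{d+2m}{d-2m}$. For $m=2$ this is the defocusing energy-critical equation of fourth order. For $m=1$ it is the classical one, with time reversed. We put
\[
H=(-\Delta)^m,\qquad \kappa=\frac{d-2m}2,\qquad q_0=\frac{2(d+2m)}{d-2m},\qquad \frac1{r_0}=\frac1{q_0}+\frac1d .
\]
The scaling $u\mapsto\lambda^\kappa u(\lambda^{2m}t,\lambda x)$ preserves the equation, the $L^{q_0}_{t,x}$ norm and the conserved energy
\[
E(u)=\frac12\|u\|_{\dot H^m}^2+\frac1{p+1}\|u\|_{L^{p+1}}^{p+1}.
\]
We will treat the more general equation
\begin{equation}\label{eq}
iu_t+Hu+F(u)=0,\qquad F(z)=g(|z|)|z|^{p-1}z,
\end{equation}
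where $g$ is locally Lipschitz on $(0,\infty)$, $g\ge1$ and $0\le sg'(s)\le g(s)$.

\begin{definition}[Solutions]
A solution on a compact interval $I$ is a function $u\in C(I;\dot H^m)$ with $\nabla u\in L^{q_0}_tL^{r_0}_x(I\times\R^d)$ that satisfies the Duhamel formula for \eqref{eq}. On other intervals we require this on each compact subinterval.
\end{definition}

Every $u_0\in\dot H^m$ generates a unique maximal solution of \eqref{nls}, which conserves the energy. If its $L^{q_0}_{t,x}$ norm is finite, it is global and scatters in $\dot H^m$ in both time directions \cite{CW,TV,Pa1}. Our main result is a bound for this norm.

\begin{theorem}\label{main}
Let $m\in\{1,2\}$ and $d>2m$. Every maximal solution of \eqref{nls} is global and scatters, and if its energy is $E$, then
\begin{equation}\label{bound}
\int_\R\int_{\R^d}|u(t,x)|^{\frac{2(d+2m)}{d-2m}}\,dx\,dt\le\exp\big(C(1+E)^C\big),\qquad C=C(d).
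\end{equation}
\end{theorem}

For $m=1$ and radial data, a finite bound was first obtained by J.~Bourgain \cite{Bo} in dimensions three and four; see also M.~Grillakis \cite{Gr}. T.~Tao \cite{Tao1} then proved \eqref{bound} for radial data in all dimensions. General data were treated by J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao \cite{CKSTT} for $d=3$, by E.~Ryckman and M.~Visan \cite{RV} for $d=4$, and by M.~Visan \cite{V} for $d\ge5$. These proofs use induction on energy, and the resulting bounds are at best towers of exponentials whose height grows with $E$. The later proofs \cite{KV1,KV2} follow the concentration compactness method of C.~E.~Kenig and F.~Merle \cite{KM} and give no explicit bound.

For $m=2$, B.~Pausader obtained a finite bound for radial data \cite{Pa1} and for general data in dimension eight \cite{Pa2}. C.~Miao, G.~Xu and L.~Zhao \cite{MXZ} treated general data for $d\ge9$, again by compactness, and stated the result for all $d\ge5$ as a conjecture. Theorem~\ref{main} contains that conjecture. Its main content, however, is the size of the bound. To our knowledge, no estimate by a fixed number of exponentials was known for non-radial solutions of either equation in any dimension. We do not know whether a polynomial bound holds.

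Theorem~\ref{main} follows from the local theory and an a priori estimate.

\begin{theorem}\label{apriori}
Let $A\ge2$, and let $u$ solve \eqref{eq} on $I=[t_-,t_+]$ with
\begin{equation}\label{A}
g\le A,\qquad \sup_{t\in I}\|u(t)\|_{\dot H^m}\le A .
\end{equation}
Then $\int_I\int|u|^{q_0}\,dx\,dt\le\exp(A^C)$, where $C=C(d)$.
\end{theorem}

The explicit dependence on $g$ allows us to go slightly beyond critical growth.

\begin{corollary}\label{loglog}
Let $(m,d)$ be $(1,3)$, $(2,5)$ or $(2,6)$, and let $g(s)=(\log\log(16+s^2))^\gamma$ with $\gamma>0$ small. For every $u_0\in H^{2m}(\R^d)$, the $H^{2m}$ solution of \eqref{eq} is global, bounded in $H^{2m}$, and belongs to $L^{q_0}(\R\times\R^d)$.
\end{corollary}

For $m=1$ and radial data such a result is due to T.~Roy \cite{Roy}. For some supercritical powers the second order equation has smooth solutions that blow up \cite{MRRS,BCGS}.

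\begin{definition}[Bubbles]
Let $\eta>0$. A pair $(t,N)$, with $t\in I$ and $N$ dyadic, is a bubble if $\|P_Nu(t)\|_{L^\infty}\ge\eta N^\kappa$.
\end{definition}

Write $\ell_\pm(t)=e^{i(t-t_\pm)H}u(t_\pm)$. The heart of the paper is the following local statement, in which all constants are powers of $A$.

\begin{theorem}[Origin of bubbles]\label{local}
For each sufficiently large $C_0$ there is $C_1$ with the following property. Assume \eqref{A} with $A\ge C_1$, and set $\eta=A^{-C_0}$ and $\Lambda=A^{C_1}$. If $(t_0,N)$ is a bubble and $J=\{t:|t-t_0|\le\Lambda N^{-2m}\}$, then one of the following holds.
\begin{enumerate}
\item[\rm I.] There is a bubble $(t,M)$ with $t\in J$ and $N/\Lambda\le M\le N/2$.
\item[\rm II.] $\|P_M\ell_\pm(t)\|_{L^\infty}\ge\Lambda^{-1}N^\kappa$ for some sign, some $t\in J$ and some $N/\Lambda\le M\le\Lambda N$.
\item[\rm III.] $J\not\subset I$.
\end{enumerate}
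\end{theorem}

The bubbles therefore form a forest with polynomially many roots and polynomial branching. Its depth is also polynomial, because each bubble leaves some energy behind at its own scale. This last observation, and the use of $\ell_\pm$, come from the radial arguments in \cite{Bo,Tao1}.

To prove Theorem~\ref{local} we suppose that all three alternatives fail. No minimal solution is available, and $u$ may contain many bubbles as well as dispersed waves. We show that nevertheless $u$ behaves, on all polynomially large regions, like a solution of finite mass that does not radiate. For $d\ge4m$ we use the double Duhamel argument of \cite{CKSTT,Tao2,KV1,MXZ}, applied to finite differences. For $d<4m$ this is not enough. There we use the Morawetz inequality \cite{LiS,LeS}, with a frequency cutoff, to limit the time that the nonlinearity can spend in a ball or a moving tube, and we feed this back into the double Duhamel formula. Finally, an interaction estimate shows that the solution is small at most times, in contradiction with the conservation of mass. This estimate is a variant of the one in \cite{CKSTT0}, written for tensor products as in \cite{CGT}, with a weight adapted to the fourth order symbol.

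Section 2 contains the preliminaries. In Section 3 we deduce Theorem~\ref{apriori} and Corollary~\ref{loglog} from Theorem~\ref{local}. Sections 4, 5 and 6 establish the double Duhamel formula, decay at low frequencies, and the bound on the mass. Section 7 completes the proof when $(m,d)\ne(1,3)$, and Section 8 treats that case.

\section{Notations and preliminaries}
We assume \eqref{A} throughout, with $A$ large. The letters $C,c$ denote positive constants, and $X\lesssim Y$ means $X\le CY$. We write $\langle x\rangle=(1+|x|^2)^{1/2}$, $\langle f,h\rangle=\operatorname{Re}\int f\bar h$, $\delta_hf=f(\cdot+h)-f$ and $\omega(\xi)=|\xi|^{2m}$.

Fix a smooth radial cutoff $0\le\chi\le1$ that equals $1$ for $|x|\le1$ and vanishes for $|x|\ge2$. Let $P_{\le N}$ have symbol $\chi(\xi/N)$, and let $P_N=P_{\le N}-P_{\le N/2}$. We write $u_N=P_Nu$, and similarly $u_{\le N}$ and $u_{>N}$. Frequencies are always rounded to dyadic numbers. We will use
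\begin{gather*}
\|u\|_{L^{p+1}}\lesssim A,\qquad \|u_N\|_{L^q}\lesssim AN^{\kappa-d/q}\quad(q\ge2),\\
|F(z)-F(w)|\lesssim A(|z|+|w|)^{p-1}|z-w| .
\end{gather*}

The Hessian of $\omega$ is positive definite away from the origin. Let $\psi$ be smooth and supported in $\frac18\le|\xi|\le8$, let $s,s'\ge0$ and $|\zeta|\le M/100$, and put $\lambda=\langle M^{2m}(s+s')\rangle$. Stationary phase gives, for every $k$,
\begin{equation}\label{kernel}
\Big|\int e^{ix\cdot\xi+is\omega(\xi)+is'\omega(\xi+\zeta)}\psi(\xi/M)\,d\xi\Big|\lesssim_k M^d\lambda^{-d/2}\langle Mx/\lambda\rangle^{-k}.
\end{equation}
Define
\[
\|u\|_{\dot S}^2=\sum_N\Big(N^{2m}\|u_N\|_{L^\infty_tL^2_x}^2+N^{4m-2}\|u_N\|^2_{L^2_tL_x^{2d/(d-2)}}\Big).
\]
By \eqref{kernel}, the endpoint Strichartz estimate \cite{KT}, Bernstein's inequality and Littlewood--Paley theory,
\begin{equation}\label{str}
\|\nabla u\|_{L^{q_0}_tL^{r_0}_x}\lesssim\|u\|_{\dot S}\lesssim\|u(t_0)\|_{\dot H^m}+\|\nabla(iu_t+Hu)\|_{L^2_tL_x^{2d/(d+2)}}.
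\end{equation}
For a solution, the last term is $\lesssim A\|u\|_{L^{q_0}_{t,x}}^{p-1}\|\nabla u\|_{L^{q_0}_tL^{r_0}_x}$.

\begin{lemma}[Existence of bubbles]\label{exist}
There is $\delta=A^{-C}$ such that, if $\eta=A^{-C_0}$ with $C_0$ large and $\|u\|_{L^{q_0}(I'\times\R^d)}=\delta$, then there is a bubble $(t,N)$ with $t\in I'$ and $|I'|\ge A^{-C}N^{-2m}$.
\end{lemma}
\begin{proof}
Choose $\delta$ so that \eqref{str} gives $\|u\|_{\dot S(I')}\lesssim A$. Since $\|u_{\le N_0}\|_{L^{q_0}_{t,x}}\lesssim A(N_0^{2m}|I'|)^{1/q_0}$, this norm is at most $\delta/2$ for some $N_0$ with $N_0^{2m}|I'|\ge A^{-C}$. Put $a=2(d+2)/d$, $s=m+(2m-2)/a$ and
\[
\beta=\sup_{t\in I',\,N>N_0}N^{-\kappa}\|u_N(t)\|_{L^\infty},\qquad \Gamma(t,x)=\sup_NN^s|u_N(t,x)| .
\]
By interpolation, $\|\Gamma\|_{L^a_{t,x}}\lesssim\|u\|_{\dot S}$. As $a(s+\kappa)=q_0\kappa$, summing $\min(\beta N^\kappa,\Gamma N^{-s})$ over $N$ gives $|u_{>N_0}|^{q_0}\lesssim\beta^{q_0-a}\Gamma^a$. Hence $\beta\ge A^{-C}$.
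\end{proof}

\begin{lemma}[Persistence of mass]\label{persist}
Let $\eta=A^{-C_0}$. There is $C=C(d,C_0)$ such that the following hold.
\begin{enumerate}
\item[\rm(i)] If $|u_1(t_0,x_0)|\ge\eta/2$, $R\ge A^C$ and $|t-t_0|\le A^{-C}R$, then $\|u(t)\|_{L^2(B(x_0,R))}\gtrsim\eta$.
\item[\rm(ii)] For $t\in I$ and $L\ge A$, at most $L^C$ frequencies $N$ admit a bubble $(t',N)$ with $|t'-t|\le LN^{-2m}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\psi=\chi(2(x-x_0)/R)$ and $\mathsf m(t)=\int\psi^8|u|^2$. The kernel of $P_1$ decays rapidly, so $\mathsf m(t_0)\gtrsim\eta^2$. The nonlinearity does not contribute to $\mathsf m'$. For $m=1$ we get $|\mathsf m'|\lesssim AR^{-1}\mathsf m^{1/2}$. For $m=2$ we get $|\mathsf m'|\lesssim AR^{-1}(\|\psi^7\nabla u\|_{L^2}+\mathsf m^{1/2})$, and integration by parts gives $\|\psi^7\nabla u\|_{L^2}^2\lesssim\mathsf m^{1/2}(A+\|\psi^7\nabla u\|_{L^2})$. In both cases $|\mathsf m'|\lesssim A^2/R$ as long as $\mathsf m\le1$. This proves (i).

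For (ii), rescale to $N=1$ and apply (i) with $R=A^CL$. If $L'$ is a large power of $L$, then $\|u_{>L'}\|_{L^2}$ and $R^{d/2}\|u_{\le1/L'}\|_{L^\infty}$ are much smaller than $\eta$. Undoing the scaling, we obtain
\[
\sum_{N/L'<M\le NL'}\|u_M(t)\|_{\dot H^m}^2\ge L^{-C}.
\]
Sum this over the frequencies $N$ in question and use \eqref{A}.
\end{proof}

For a real vector field $\bb$, the operator $\A=\bb\cdot\nabla+\frac12\dv\bb$ is skew-symmetric. If $w_t=i(Hw+G)$, then
\begin{equation}\label{mom}
\frac12\frac d{dt}\langle w,i\A w\rangle=\langle Hw,\A w\rangle+\langle G,\A w\rangle .
\end{equation}
Integration by parts gives
\begin{align}
\langle F(u),\A u\rangle&=\int(\dv\bb)\,\Pi(u),\label{press}\\
\langle-\Delta w,\A w\rangle&=\int\partial_j\bb_k\operatorname{Re}(\partial_jw\,\partial_k\bar w)-\frac14\int(\Delta\dv\bb)|w|^2.\label{kin}
\end{align}
Here $\Pi(z)=\frac12g(|z|)|z|^{p+1}-\int_0^{|z|}g(s)s^p\,ds$, so $|z|^{p+1}\lesssim\Pi(z)\le A|z|^{p+1}$. For smooth compactly supported $\bb$, the term $\langle Hw,\A w\rangle$ is a bounded quadratic form on $H^m$. Moreover $F(u)\in L^\infty_tL^{(p+1)'}_x$, and \eqref{str} gives $\nabla u\in L^2_tL^{p+1}_{x,\rm loc}$. Our uses of \eqref{mom} are therefore justified by mollification.

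The next lemma is the sign condition behind the Morawetz inequalities of \cite{LiS,LeS}.

\begin{lemma}\label{sign}
If $\bb=x/|x|$ and $w\in C_c^\infty(\R^d)$, then $\langle Hw,\A w\rangle\ge0$.
\end{lemma}
\begin{proof}
Let $Q_a(w)$ be the right side of \eqref{kin} for $\bb=\nabla a$, and take $a=r=|x|$. For $m=1$ the claim follows from the convexity of $a$ and $\Delta^2a\le0$. For $m=2$, commuting derivatives gives $\langle\Delta^2w,\A w\rangle=2\sum_lQ_a(\partial_lw)-Q_{\Delta a}(w)$. With $\nabla_\perp$ the angular gradient, this equals
\[
2\int\sum_l\frac{|\nabla_\perp\partial_lw|^2}r+(d-1)\int\frac{\frac{d-3}2|\nabla w|^2+|\nabla_\perp w|^2-2|w_r|^2}{r^3}+\frac14\int(\Delta^3a)|w|^2,
\]
and $\Delta^3a$ is a nonnegative measure for $d\ge5$. Taking the tangential trace of the Hessian of $w$, we find
\[
\sum_l|\nabla_\perp\partial_lw|^2\ge\frac1{d-1}\Big|\frac{d-1}rw_r+\frac{\Delta_Sw}{r^2}\Big|^2\ge\frac{d-1}{r^2}|w_r|^2+\frac2{r^3}\operatorname{Re}(w_r\Delta_S\bar w),
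\]
where $\Delta_S$ is the Laplacian of the unit sphere. The last term, divided by $r$, has integral $(d-5)\int r^{-3}|\nabla_\perp w|^2\ge0$. The other term cancels the only negative contribution above.
\end{proof}

\section{Counting bubbles}
In this section we assume Theorem~\ref{local}.

\begin{proof}[Proof of Theorem \ref{apriori}]
Replacing $A$ by a fixed power of itself, we may assume that it is large. A \emph{cell} is a pair $(N,J)$ with $J=[jN^{-2m},(j+1)N^{-2m})$, $j\in\mathbb Z$. Call it \emph{active} if there is a bubble $(t,N)$ with $t\in J$, and choose one such bubble for each active cell.

Split $I$ into consecutive intervals on which the $L^{q_0}_{t,x}$ norm equals $\delta$, and one remaining interval. Lemma~\ref{exist} assigns an active cell to each of the former, and each cell is used at most $A^C$ times. It therefore suffices to count the active cells.

If the chosen bubble of an active cell satisfies alternative I, we select one such $(t,M)$ and call its cell the \emph{parent}. Otherwise we call the cell a \emph{root}. A cell is the parent of at most $\Lambda^C$ cells.

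Consider a chain of successive parents, with chosen bubbles $(t_0,N_0),(t_1,N_1),\dots$. We have $N_{k+1}\le N_k/2$ and $|t_{k+1}-t_k|\le2\Lambda N_{k+1}^{-2m}$, so $|t_k-t_0|\le4\Lambda N_k^{-2m}$. By Lemma~\ref{persist}(ii) at time $t_0$, the chain reaches a root after at most $\Lambda^C$ steps.

The same lemma at the times $t_\pm$ shows that at most $\Lambda^C$ roots satisfy III. For II, the Sobolev inequality in $t$, Bernstein's inequality and the Strichartz estimate give
\[
\sum_{J:\ (M,J)\text{ a cell}}\ \sup_{t\in J}\|P_M\ell_\pm(t)\|_{L^\infty}^2\lesssim M^{2\kappa}\|P_Mu(t_\pm)\|_{\dot H^m}^2 .
\]
Hence $\|P_M\ell_\pm\|_{L^\infty}$ exceeds $\Lambda^{-1-\kappa}M^\kappa$ on at most $\Lambda^C$ cells in all, and each of these accounts for at most $\Lambda^C$ roots. The number of active cells is thus at most $\Lambda^{C\Lambda^C}\le\exp(A^{C'})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{loglog}]
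Here $p$ is an odd integer, $F$ is smooth and $2m>d/2$. So there is a maximal $H^{2m}$ solution, it conserves mass and energy, and it continues as long as it is bounded in $H^{2m}$. Let $I\ni0$ be a compact part of its lifespan, and let $B=\|u\|_{L^\infty(I\times\R^d)}$. We may replace $g(s)$ by $g(\min(s,B))$, so Theorem~\ref{apriori} applies with $A=C(u_0)g(B)$.

The Gagliardo--Nirenberg inequality gives
\[
\|\nabla^{m+1}F(u)\|_{L^2_tL_x^{2d/(d+2)}}\lesssim A\|u\|^{p-1}_{L^{q_0}_{t,x}}\|\nabla^{m+1}u\|_{L^{q_0}_tL^{r_0}_x}.
\]
Split $I$ into $\exp(A^C)$ intervals on which $A\|u\|_{L^{q_0}_{t,x}}^{p-1}$ is small, and apply \eqref{str} to $\nabla^mu$ on each. We get
\[
B\lesssim\sup_I\|u\|_{H^{2m}}\le C(u_0)\exp\exp(A^C).
\]
If $\gamma C<1$, this bounds $B$, and hence $A$, independently of $I$.
\end{proof}

\section{Double Duhamel formula}
The rest of the paper proves Theorem~\ref{local}. Fix a large $C_0$ and suppose that the theorem fails for every $C_1=n\in\mathbb N$. We obtain a sequence of solutions with $A=A_n\ge n$, $\eta=A^{-C_0}$ and $\Lambda=A^n$. We suppress the index $n$. After scaling and translation, $[-\Lambda,\Lambda]\subset I$, $|u_1(0,0)|\ge\eta/2$, and for $|t|\le\Lambda$,
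\begin{align}
\|u_M(t)\|_{L^\infty}&<\eta M^\kappa &&(\Lambda^{-1}\le M\le\tfrac12),\label{quiet}\\
\|P_M\ell_\pm(t)\|_{L^\infty}&<\Lambda^{-1} &&(\Lambda^{-1}\le M\le\Lambda).\label{norad}
\end{align}
We never pass to a limit. The sequence only serves to keep track of powers of $A$, through the following conventions.

The \emph{range of level $K$} consists of the times, points and velocities of modulus at most $A^K$, and the frequencies, radii and durations in $[A^{-K},A^K]$. A parameter is \emph{tame} if it lies in a range whose level is independent of $n$. From now on all parameters are tame, and
\[
\|f\|_q:=\|f\|_{L^q(|x|\le A^K)} .
\]
We keep $\|f\|_{L^q}$ for the norm on the whole space.

We write $X\la Y$ if there is $C$ such that, for all $K$ and $k$, we have $X\le A^CY+A^{-k}$ for large $n$. Here $X$ is formed in the range of level $K$, while the norms, suprema, dyadic sums and integrals in $Y$ extend over a range of some level $K'(K,k)$. The essential point is that $C$ does not depend on $K$ or $k$. An error that can be made smaller than any given $A^{-k}$ is called \emph{negligible}. Three remarks will be used freely.
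\begin{enumerate}
\item[(a)] A range contains $O(\log A)$ dyadic numbers. So logarithms can be dropped, and dyadic sums can be replaced by suprema. By Bernstein's inequality, the frequencies below a large enough range make a negligible contribution to $\|u\|_q$. The same holds for the frequencies above it if $2\le q<p+1$.
\item[(b)] A kernel that decays faster than every power beyond the distance $\rho$ can be truncated at $A\rho$, with negligible error. In particular $P_M$ and $P_Me^{isH}$ obey the same estimates in the norms $\|\cdot\|_q$ as in $L^q$.
\item[(c)] (Absorption.) Let $X(K)$ be a supremum over the range of level $K$, and suppose that one tame number bounds $X(K)$ for every $K$, when $n$ is large. If $X(K)\le A^{-1}X(K')+Y$ up to negligible errors, with $Y$ independent of $K$, then finitely many iterations give $X\la Y$.
\end{enumerate}
The exponents implicit in (a), (b) and in the two lemmas below depend only on $d$. Later ones may also depend on $C_0$. We abbreviate $F(t)=F(u(t))$.

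\begin{lemma}[Duhamel formula without linear term]\label{duh}
Let $P$ be $P_M$ or $P_{\le M}$. Given $k$, for every sufficiently large tame $W$ and both signs,
\[
Pu(t)=\pm i\int_0^We^{\pm isH}PF(t\mp s)\,ds+O_{L^\infty(\R^d)}(A^{-k}).
\]
\end{lemma}
\begin{proof}
Use the Duhamel formula from $t_\mp$. The linear term is negligible by \eqref{norad} and Bernstein's inequality. Define $b$ and $r$ by $d/b=\kappa+\frac12$ and $d/r=d/b+2m$, so that $r\ge1$. On all of $I$ we have $\|\delta_hu\|_{L^b}\lesssim A|h|^{1/2}$, and hence $\|\delta_hF\|_{L^r}\le A^C|h|^{1/2}$. Thus $\|P_NF\|_{L^r}\le A^CN^{-1/2}$, and \eqref{kernel} gives
\[
\|e^{\pm isH}P_NF\|_{L^\infty}\le A^CN^{\kappa+2m}\langle N^{2m}s\rangle^{-m-1/2}.
\]
The integral over $s\ge W$ is at most $A^CN^\kappa\langle N^{2m}W\rangle^{-1/2}$. Its sum over $N\le M$ decays like a power of $W$.
\end{proof}

\begin{lemma}[Double Duhamel formula]\label{dd}
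Let $1\le r\le2$, $\gamma=d(\frac1r-\frac12)$ and $\lambda=\langle M^{2m}(s+s')\rangle$. With integration over $s,s'>0$,
\begin{align}
\|u_M(t)\|_2^2&\la\iint M^{2\gamma}\lambda^{-\gamma}\|P_MF(t-s)\|_r\|P_MF(t+s')\|_r\,ds\,ds',\label{dd1}\\
\|u_M(t)\|_2^2&\la\iint M^d\lambda^{-d/2}\iint_{|x-x'|\le A\lambda/M}|F(t-s,x)||F(t+s',x')|\,dx\,dx'\,ds\,ds'.\label{dd2}
\end{align}
In particular, if $\gamma\ge2$, then
\begin{equation}\label{dd3}
\|u_M(t)\|_2\la M^{\gamma-2m}\sup_{t'}\|P_MF(t')\|_r .
\end{equation}
\end{lemma}
\begin{proof}
Fix a Schwartz function $\phi\ge0$ with $\phi\ge1$ on the unit ball and $\hat\phi$ supported in the unit ball. Let $\phi_R=\phi(\cdot/R)$, where $R\ge A^K+100/M$. In $\int\phi_R\,u_M\bar u_M$, express one factor by Lemma~\ref{duh} from the past and the other from the future. The error is negligible, because $\|\phi_R\|_{L^1}$ is tame. By (b), the sources can be restricted to a tame ball.

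They are paired through the operator $\tilde P_Me^{is'H}\phi_Re^{isH}\tilde P_M$, where $\tilde P_M$ is $P_M$ or a fattened version of it. This operator is bounded on $L^2$. Write $\phi_R$ as a superposition of characters $e^{ix\cdot\zeta}$ with $|\zeta|\le1/R$. Then \eqref{kernel} bounds its kernel by $M^d\lambda^{-d/2}\langle M(x-x')/\lambda\rangle^{-k}$. This gives \eqref{dd2}, and interpolation gives \eqref{dd1}. For $\gamma\ge2$ the double integral of $M^{4m}\lambda^{-\gamma}$ grows at most logarithmically, whence \eqref{dd3}.
\end{proof}

\section{Decay at low frequencies}
\begin{proposition}\label{low}
Let $(m,d)\ne(1,3)$ and $s_*=\max(2m-\frac d2,0)$. Then $\|u_M(t)\|_2\la M^{-s_*}$.
\end{proposition}
\begin{proof}
By \eqref{quiet} and interpolation, $\|u_M\|_{p+1}\le A^C\eta^c$ for $M\le\frac12$. Also
\[
\min(|u|,\eta)\le|u_{\le1/2}|+\min(|u_{>1/2}|,\eta),\qquad \|u_{>1/2}\|_{L^2}\lesssim A .
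\]
Hence $\||u|^{p-1}\mathbf 1_{|u|\le\eta}\|_{d/2m}\le A^C\eta^c$. In this proof $C$ and $c$ depend only on $d$, while $C'$ may depend on $C_0$. The set $\{|u(t)|>\eta\}$ has measure at most $A^{C'}$.

Suppose that $\|u_M\|_2\la M^{-s}$ for $M\le1$, where $s_*<s\le m$. This is true for $s=m$. We prove the same bound with $s'=\max(s-1,s_*)$, which suffices. Define $b$ and $r$ by $d/b=d/2-s'$ and $d/r=d/b+2m$. Then $2\le b<p+1$, $1\le r<(p+1)'$ and $\gamma=2m-s'\ge2$. We split $|u|^{p-1}$ according to whether $|u|\le\eta$, and use H\"older's inequality to get
\begin{equation}\label{diff}
\|\delta_hF\|_r\le A^C\eta^c\|\delta_hu\|_b+A^{C'}.
\end{equation}
Fix $M\le1$ and put
\[
X=\sup_{t,N}\min(1,N/M)\|u_N(t)\|_b .
\]
Bernstein's inequality and the hypothesis give $X\la M^{s'-s}$, so (c) is applicable. We have $\|\delta_hu\|_b\le A^C\langle Mh\rangle X$, up to negligible errors. Since $P_NF$ is an integral of $\delta_hF$ against a kernel of width $1/N$, \eqref{diff} yields
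\begin{equation}\label{PF}
\|P_NF\|_r\le A^C\eta^c\max(1,M/N)X+A^{C'}.
\end{equation}
On the other hand, \eqref{dd3} and Bernstein's inequality give $\|u_N\|_b\le A^C\sup_t\|P_NF\|_r$. Thus $X\le A^C\eta^cX+A^{C'}$, with a larger range on the right. We take $C_0$ so large that $A^C\eta^c\le A^{-1}$. Then $X\la1$, with an exponent independent of $M$. Now \eqref{PF} and \eqref{dd3} give $\|u_M\|_2\la M^{-s'}$.
\end{proof}

\begin{proposition}\label{low3}
Let $(m,d)=(1,3)$. Then $\|u_M(t)\|_\infty\la M$, and $\|u(t)\|_q\la1$ for $4\le q\le6$.
\end{proposition}
\begin{proof}
Put $\beta_M=M^{-1/2}\sup_t\|u_M\|_\infty$. Lemma~\ref{duh} and \eqref{kernel} give $\|u_M\|_\infty\la M\sup_t\|P_MF\|_1$. Write $F(u)=[F(u)-F(u_{\le M})]+F(u_{\le M})$, and put a derivative on the last term. Then
\[
\|P_MF\|_1\la\|u_{>M}\|_5^5+M^{-1}\|u_{\le M}\|_8^4 .
\]
Interpolation with $\|u_N\|_2\lesssim A/N$ gives $\|u_N\|_5^5\la N^{-1/2}\beta_N^3$ and $\|u_N\|_8^4\la N^{1/2}\beta_N^3$. Therefore
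\[
\beta_M\le A^C\sup_N\min(N/M,M/N)^{1/2}\beta_N^3,\qquad C=C(d).
\]
Let $X_M=\sup_N\min(N/M,M/N)^{1/2}\beta_N$, which is $\lesssim A$. By \eqref{quiet}, $\beta_M\le A^C\eta^2X_M+A^CM^{1/2}$. Since $\min(N/M,M/N)^{1/2}X_N\le X_M$, the same bound holds with $X_M$ on the left. For large $C_0$, absorption gives $X_M\la M^{1/2}$. The second claim follows by interpolation with $\|u_M\|_2\lesssim A/M$.
\end{proof}

\section{Finite mass}
Define the local mass
\[
\MM(R)=\sup_{t,x_0}\int_{B(x_0,R)}|u(t,x)|^2\,dx .
\]

\begin{lemma}[Morawetz estimate]\label{mor}
Assume that $\|F(t)\|_1\la1$, that $\|u_M(t)\|_2^2\la M^{-\mu}$ for $M\le1$ with $\mu\ge1$, and that $\MM(R)\la R^\nu$ for $R\ge1$. Let $\rho\ge1$, $M_0\le1$ and $|J|=W$. Let $\xi\in\R^d$, with $\xi=0$ if $m=2$. Then
\[
\int_J\int\frac{|u|^{p+1}\,dx\,dt}{\langle(x-x_0-2\xi t)/\rho\rangle}\la\rho(M_0+|\xi|)M_0^{-\mu}+W(1+\rho M_0+\rho|\xi|)M_0^{\frac{d-\nu}2}.
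\]
\end{lemma}
\begin{proof}
Let $a$ be the convolution of $|x|$ with a smooth probability density of width $\rho$. Then $\Delta a\sim\rho^{-1}\langle x/\rho\rangle^{-1}$. Let $\bb=\chi(x/R)^2\nabla a$, centered at $x_0+2\xi t$, where $R$ is a large tame radius. We apply \eqref{mom} to $w=u_{>M_0}$. If $\xi\ne0$ we do so after a Galilean transformation, which replaces $\nabla$ by $\nabla+i\xi$ in $\A$.

By averaging over translates, Lemma~\ref{sign} holds for $\nabla a$. Applying it to $\chi(x/R)w$ shows that the kinetic term is nonnegative up to $O(R^{-1}\langle\xi\rangle^2\|w\|_{H^m}^2)$. This error is negligible for large $R$. The nonlinear term is
\[
\langle F(u),\A u\rangle-\langle F(u),\A u_{\le M_0}\rangle-\langle F(u),P_{\le M_0}\A w\rangle .
\]
By \eqref{press}, the first summand controls $\rho^{-1}$ times the spatial integral in the statement, up to a negligible error.

In the last summand write $\bb\cdot\nabla w=\dv(\bb w)-(\dv\bb)w$, and let the divergence fall on the kernel of $P_{\le M_0}$. The bound on $\MM(A/M_0)$ and the Cauchy--Schwarz inequality give
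\[
\|\A u_{\le M_0}\|_\infty+\|P_{\le M_0}\A w\|_\infty\la(\rho^{-1}+M_0+|\xi|)M_0^{\frac{d-\nu}2}.
\]
Finally, Hardy's inequality gives $\|\A u_N\|_2\la(N+|\xi|)\|u_N\|_2$. As $i\A$ is symmetric,
\[
|\langle w,i\A w\rangle|\la\sum_{M_0<N\le N'}(N+|\xi|)\|u_N\|_2\|u_{N'}\|_2\la(M_0+|\xi|)M_0^{-\mu}.
\]
Integrate over $J$ and multiply by $\rho$.
\end{proof}

\begin{proposition}\label{mass}
Let $(m,d)\ne(1,3)$. Then $\|u(t)\|_2\la1$, and there is $q\in(2,p+1)$ such that, for every interval $J$,
\begin{equation}\label{star}
\frac1{|J|}\int_J\|u(t)\|_2^2\,dt\la\sup_{|J'|=|J|}\frac1{|J'|}\int_{J'}\|u(t)\|_q\,dt .
\end{equation}
\end{proposition}
\begin{proof}
Suppose first that $d\ge4m$. The mass bound is Proposition~\ref{low}. Take $r=\frac{2d}{d+4m}$ and $q=rp\in(2,p+1)$. Then $\|F\|_r\la\|u\|_q^p\la\|u\|_q\la1$. In \eqref{dd1}, bound one source by $1$ and integrate it out. This gives
\[
\|u_M(t)\|_2^2\la\int M^{2m}\langle M^{2m}s\rangle^{1-2m}\|u(t-s)\|_q\,ds,
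\]
which implies \eqref{star}.

There remain the cases $m=2$, $5\le d\le7$. By Proposition~\ref{low}, $\|u\|_q\la1$ for $\frac d{d-4}\le q\le p+1$. In particular $\|F\|_1\la1$. Let $\phi=\langle(x-x_0)/\rho\rangle^{-1}$ with $\rho\ge1$.

\emph{Step 1.} We claim that
\begin{equation}\label{theta}
\sup_{|J|=W}\int_J\int\phi|u|^p\la\sup_{|J|=W}\int_J\int\phi|u|^{p+1}.
\end{equation}
Let $X$ be the left side, so that $X\la W$. We have $\phi(x)\lesssim\langle x-x'\rangle\phi(x')$. So Lemma~\ref{duh} and \eqref{kernel} give
\[
\|\phi u_M(t)\|_\infty\la M^d(1+M^{-1})\int\langle M^4s\rangle^{1-d/2}\|\phi F(t-s)\|_1\,ds .
\]
Since $d\ge5$, the integral of this over $t\in J$ is $\la M^{d-4}(1+M^{-1})X$. Put $\tilde q=p-\frac12$, so that $\tilde q-1\ge2$. By Bernstein's inequality and Proposition~\ref{low},
\[
M^{d-4}(1+M^{-1})\|u_M\|_{\tilde q-1}^{\tilde q-1}\la\begin{cases}M^{3-\kappa},&M\le1,\\ M^{-\kappa/2},&M\ge1.\end{cases}
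\]
Both bounds are at most $1$. Hence $\int_J\int\phi|u_M|^{\tilde q}\la X$, and so $\int_J\int\phi|u|^{\tilde q}\la X$. Now use $|u|^p\le\epsilon^{1/2}|u|^{\tilde q}+\epsilon^{-1}|u|^{p+1}$, with $\epsilon$ a suitable negative power of $A$, and absorb. This proves \eqref{theta}.

\emph{Step 2.} Let $\mathcal T(\rho,W)$ be the supremum of $\int_J\int_B|F|$ over intervals $J$ of length $W$ and balls $B$ of radius $\rho$. Decompose \eqref{dd2} according to the size of $s+s'$. With $\lambda\ge1$ dyadic and $W=\lambda M^{-4}$,
\begin{equation}\label{res}
\|u_M(t)\|_2^2\la\sum_\lambda M^{d-8}\lambda^{2-d/2}\,\frac{\mathcal T(A\lambda/M,W)}W\cdot\frac1W\int_0^W\|F(t-s)\|_1\,ds .
\end{equation}
Suppose that $\|u_M\|_2^2\la M^{-\mu}$ for $M\le1$, where $1\le\mu\le3$. This is true for $\mu=3$. By Bernstein's inequality, $\MM(R)\la R^\mu$. Lemma~\ref{mor} and \eqref{theta} give
\begin{equation}\label{T}
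\mathcal T(\rho,W)\la\rho M_0^{1-\mu}+W(1+\rho M_0)M_0^{\frac{5-\mu}2}.
\end{equation}
For $M\le1$, the term of index $\lambda$ in \eqref{res} is therefore
\[
\la\lambda^{-1/2}\Big[M_0^{1-\mu}+M^{-3}(1+\lambda M_0/M)M_0^{\frac{5-\mu}2}\Big].
\]
Choose $M_0=M^{6/(\mu+3)}\lambda^{-1/4}$. Then $1+\lambda M_0/M\le2\lambda^{3/4}$, all powers of $\lambda$ are nonpositive, and we obtain $\|u_M\|_2^2\la M^{-6(\mu-1)/(\mu+3)}$. The exponent improves from $3$ to $2$, then to $\frac65$, and then to $\frac27$.

We may thus take $\mu=1$ in \eqref{T}. Choosing $M_0$ small, we get $\mathcal T(\rho,W)\la\rho$. Use this in \eqref{res} for $M\le1$, and use $\mathcal T\la W$ for $M\ge1$. The factor in front of the time average is then $\la M^{d-5}$ and $\la M^{d-8}$ respectively, hence $\la1$. This proves the mass bound, and \eqref{star} with $q=p$.
\end{proof}

\section{The interaction virial estimate}
The function $U(t,x,y)=u(t,x)u(t,y)$ solves
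\[
U_t=i\big(H_x+H_y+V(x)+V(y)\big)U,\qquad V=g(|u|)|u|^{p-1}.
\]
We apply \eqref{mom} on $\R^{2d}$, with $H_x+H_y$ in place of $H$ and
\begin{equation}\label{field}
\bb=\phi(x,y)\,\big(b(x-y),-b(x-y)\big),
\end{equation}
where $\phi\ge0$ is a symmetric cutoff and $b$ is odd. The part of $\A$ that acts in $y$ is skew-symmetric and commutes with $V(x)$. By symmetry and \eqref{press}, the nonlinear term therefore equals
\begin{equation}\label{nl2}
2\iint\dv_x\big(\phi\,b(x-y)\big)\,\Pi(u(x))\,|u(y)|^2\,dx\,dy .
\end{equation}

\begin{proposition}\label{virial}
Assume that $\|u(t)\|_2\la1$, and let $2<q<p+1$. There is $c>0$ such that $\frac1W\int_J\|u(t)\|_q\,dt\la W^{-c}$ for every interval $J$ of length $W\ge1$.
\end{proposition}
\begin{proof}
In \eqref{field} take
\[
b(z)=z\langle z/W^{1/2}\rangle^{-1/2},\qquad \phi=\chi(x/R)\chi(y/R)\chi((x-y)/W),
\]
where $R\ge W$ is larger than the range under consideration. Then $|\bb|\lesssim W^{3/4}$ and $|b||\nabla\phi|\lesssim W^{-1/4}$. The derivatives of $\bb$ of order at least two are $O(W^{-1/2})$, and so is $\nabla(\phi Db)$. On any tame ball $\|U\|_{H^m}\la1$. Hence $|\langle U,i\A U\rangle|\la W^{3/4}$.

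For $m=1$ the kinetic term is given by \eqref{kin}. For $m=2$ it equals
\[
\langle\Delta_xU,[\Delta_x,\A]U\rangle+\langle\Delta_yU,[\Delta_y,\A]U\rangle .
\]
In both cases, up to an error $\la W^{-1/4}$, it is a quadratic form in the derivatives of $U$ of order $m$ with symbol
\begin{equation}\label{symb}
\tfrac12\phi\,\big(\nabla\omega(\xi)-\nabla\omega(\xi')\big)\cdot Db(x-y)(\xi-\xi').
\end{equation}
This symbol is nonnegative. Indeed, $\nabla\omega(\xi)-\nabla\omega(\xi')=B(\xi-\xi')$, where $B$ is an average of Hessians of $\omega$. Thus $\lambda I\le B\le3\lambda I$ for some $\lambda\ge0$. The matrix $Db$ is a positive multiple of a symmetric matrix with eigenvalues in $[\frac12,1]$, that is, of $\frac34I+E$ with $\|E\|\le\frac14$. Finally,
\[
B\zeta\cdot(\tfrac34I+E)\zeta\ge(\tfrac34\lambda-\tfrac14\cdot3\lambda)|\zeta|^2=0 .
\]
Now take a partition of unity $\sum\psi_j^2=1$ on $\R^{2d}$ at scale $W^{1/4}$. Replace $U$ by the functions $\psi_jU$, and freeze the coefficients on each piece. Both operations cost $O(W^{-1/4}\|U\|_{H^m}^2)$. The frozen forms are nonnegative by Plancherel's theorem. So the kinetic term is at least $-A^CW^{-1/4}$.

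We have $\dv b\ge0$ everywhere, and $\dv b\gtrsim1$ for $|z|\le1$. Hence \eqref{mom} and \eqref{nl2} give
\[
\frac1W\int_J\Theta(t)\,dt\la W^{-1/4},\qquad \Theta(t)=\iint_{|x-y|\le1}|u(x)|^{p+1}|u(y)|^2\,dx\,dy .
\]
For a cube $Q$ of diameter one, interpolation between $L^2(Q)$ and $L^{p+1}(Q)$ gives $\|u\|_{L^q(Q)}\la\Theta^c$. By Sobolev embedding, $\sum_Q\|u\|_{L^q(Q)}^2\la1$. Therefore $\|u\|_q^q\la\Theta^{c(q-2)}$, and Jensen's inequality completes the proof.
\end{proof}

\begin{remark}
For $m=2$ and the Morawetz weight $b(z)=z/|z|$, the symbol \eqref{symb} changes sign. To see this, take $\xi\perp z$ and $\xi'=\xi/2+Lz$ with $L$ large. This is the reason for our choice of $b$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{local} for $(m,d)\ne(1,3)$]
Propositions~\ref{mass} and~\ref{virial} give
\[
\frac1W\int_0^W\|u(t)\|_2^2\,dt\la W^{-c}.
\]
By Lemma~\ref{persist}(i), $\|u(t)\|_{L^2(B(0,A^CW))}\gtrsim\eta$ for $0\le t\le W$. These bounds contradict each other when $W$ is a large power of $A$.
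\end{proof}

\section{The quintic equation in three dimensions}
Let $(m,d)=(1,3)$. By Proposition~\ref{low3}, $\|u\|_4\la1$ and $\|F\|_1\la1$. The double integral in Lemma~\ref{dd} now diverges, so we localize with a Gaussian, as in \cite{KV2}.

Fix $x_0$, $R\ge1$ and $M\ge1/R$. Let $\mathcal F_W(t)$ be the integral of $|F|$ over
\[
|t'-t|\le W,\qquad |x-x_0|\le A^2(R+MW).
\]
Let $\mathcal T_W(t)$ be the supremum of the integrals of $|F|$ over the tubes
\[
|t'-t|\le W,\qquad |x-x_0-v(t'-t)|\le A^2(R+W/R),
\]
with $|v|\le A^2(M+R/W)$. Both quantities are $\la W$.

\begin{lemma}\label{gauss}
With $W$ and $W'$ dyadic,
\[
\|u_{\le M}(t)\|_{L^2(B(x_0,R))}^2\la\sum_{W'\le W}W^{-3/2}\langle W'/R^2\rangle^{-3/2}\,\mathcal F_W\min(\mathcal F_{W'},\mathcal T_{W'}).
\]
\end{lemma}
\begin{proof}
Take $x_0=0$, and argue as in Lemma~\ref{dd} with the weight $e^{-|y|^2/R^2}$. The kernel of $P_{\le M}e^{isH}$ decays rapidly beyond the distance $M^{-1}+Ms$. So the source at time $t\mp s$ can be restricted to $|x|\le2A(R+Ms)$. The projection $P_{\le M}$ then spreads it by at most $A/M\le AR$.

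Sources at $(t-s,x)$ and $(t+s',x')$ are paired through a constant multiple of
\[
(ss')^{-3/2}\int\exp\Big(-\frac{|y|^2}{R^2}-\frac{i|y-x|^2}{4s}-\frac{i|y-x'|^2}{4s'}\Big)dy .
\]
For $s'\le s$, evaluating the Gaussian integral bounds this by
\[
Cs^{-3/2}\langle s'/R^2\rangle^{-3/2}\exp\Big(-c\,\frac{|x'+xs'/s|^2}{(R+s'/R)^2}\Big).
\]
For fixed $(s,x)$, the last factor confines $(s',x')$ to a tube of velocity $-x/s$. Decompose $s\sim W$ and $s'\sim W'$. The case $s\le s'$ is symmetric.
\end{proof}

\begin{proposition}\label{gain}
For $R\ge1$ we have $\MM(R)\la R^{29/30}$.
\end{proposition}
\begin{proof}
The terms in Lemma~\ref{gauss} are
\begin{equation}\label{terms}
\la W'^{-1/2}\langle W'/R^2\rangle^{-3/2}\min(W',\mathcal T_{W'}).
\end{equation}
Taking $M=1$, we get $\MM(R)\la R$. Hence Lemma~\ref{mor} applies with $\mu=2$ and $\nu=1$.

Now let $\epsilon=\frac1{30}$ and $M=R^{-1/2+\epsilon}$, so that $\|u_{>M}\|_2^2\la R^{1-2\epsilon}$. The quantity \eqref{terms} is $\la R^{1-\epsilon}$ unless $R^{2-2\epsilon}\le W'\le R^{2+\epsilon}$. In that case the tubes have radius $\la R^{1+\epsilon}$ and speed $\la R^{-1/2+\epsilon}$. Lemma~\ref{mor} with $M_0=R^{-2/3}$ bounds the integral of $|u|^6$ over such a tube by $A^CR^{11/6+3\epsilon}$. Since $\|u\|_4\la1$, the Cauchy--Schwarz inequality gives
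\[
W'^{-1/2}\mathcal T_{W'}\la R^{11/12+3\epsilon/2}=R^{1-\epsilon}.\qedhere
\]
\end{proof}

\begin{lemma}[Interaction Morawetz estimate]\label{im}
Suppose that $\MM(R)\la R^\mu$ for $R\ge1$, where $0<\mu<1$. Put $s=\mu(3-\mu)/2$. If $J$ has length $W\ge1$ and $B$ is a ball of radius $W$, then $\int_J\int_B|u|^4\la W^s$.
\end{lemma}
\begin{proof}
Center $B$ at the origin and put $r=W^{1-\mu/2}$. In \eqref{field} take
\[
b(z)=z/|z|,\qquad \phi=\chi((x+y)/2W)\,\chi((x-y)/r).
\]
The singular weight is treated as the limit of $z/(|z|^2+\epsilon^2)^{1/2}$. Consider first the terms in \eqref{kin} and \eqref{nl2} in which no derivative falls on $\phi$. They are nonnegative, and since $\Delta^2|z|=-8\pi\delta$, they control $\int_B|u|^4$.

The other terms are bounded by
\[
\frac{CA}r\iint\Big(|\nabla u(x)|^2+\frac{|u(x)|^2}{|x-y|^2}+|u(x)|^6\Big)|u(y)|^2\,dx\,dy,
\]
where the integral is over $|x-y|\le2r$ and $|x|\lesssim W$. By Hardy's inequality on balls of radius comparable to $r$, this is
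\[
\la r^{-1}\MM(r)\big(1+r^{-2}\MM(W)\big)\la r^{\mu-1}.
\]
Also $|\langle U,i\A U\rangle|\lesssim\iint\phi|U||\nabla U|\la\MM(r)\MM(W)^{1/2}$. Hence
\[
\int_J\int_B|u|^4\la r^\mu W^{\mu/2}+Wr^{\mu-1}=2W^s.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{local} for $(m,d)=(1,3)$]
Let $\mu$ and $s$ be as in Lemma~\ref{im}. On any ball, $\int|u|^5\le\|u\|_{L^4}^2\|u\|_{L^6}^3$. So $\mathcal F_W^2$ is at most $A^CW$ times the integral of $|u|^4$ over the region that defines $\mathcal F_W$. For $M=1$ we obtain
\[
\mathcal F_W^2\la\min\big(W^2,\,W(R+W)^s\big).
\]
The square root of the right side, multiplied by $W^{-3/2}$, decreases in $W$. Thus the terms with $W=W'$ dominate in Lemma~\ref{gauss}, and
\[
\MM(R)\la1+\sup_W\,\langle W/R^2\rangle^{-3/2}\min\big(W^{1/2},W^{-1/2}(R+W)^s\big)\la R^{s/2}+R^{2s-1}.
\]
We have $s/2\le\frac34\mu$ and $2s-1=\mu-(1-\mu)^2$. Starting from Proposition~\ref{gain}, finitely many iterations therefore give $\mu=\frac13$. So Lemma~\ref{im} holds with $s=\frac49$.

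Choose $M\ge1$, a fixed power of $A$, such that $\|u_{>M}\|_{L^2}$ is much smaller than $\eta$. Take $x_0=0$ and $T=A^{-C}R$. By Lemma~\ref{persist}(i), for large $R$,
\[
\|u_{\le M}(t)\|_{L^2(B(0,R))}\gtrsim\eta\qquad(0\le t\le T).
\]
On the other hand, Fubini's theorem and Lemma~\ref{im} give
\[
\frac1T\int_0^T\mathcal F_W(t)^2\,dt\la W\,\frac{\min(W,T)}T\,(R+W)^{4/9}.
\]
Since $\mathcal F_{W'}\le\mathcal F_W$ for $W'\le W$, Lemma~\ref{gauss} yields
\[
\eta^2\la\sup_W\,W^{-1/2}\,\frac{\min(W,T)}T\,(R+W)^{4/9}\la R^{-1/18}.
\]
This is false when $R$ is a large power of $A$. The proof of Theorem~\ref{local}, and with it that of Theorem~\ref{main}, is complete.
\end{proof}

\end{document}
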